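\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\spn}{\operatorname{span}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\title{Ergodic Theorems for Riemannian Balls in Higher-Rank Sol-Type Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We solve the ball averaging problem, in $L^p$ for $p>1$, for every left-invariant Riemannian metric on a Sol-type group $G=N\rtimes\R^k$. The mean ergodic theorem, the pointwise ergodic theorem and the Hardy--Littlewood maximal inequality are each equivalent to a finite condition on the roots. All three hold on a certain unimodular group $\R^4\rtimes\R^2$ of exponential growth, and also for a word metric on a finitely presented metabelian group of Baumslag. The main tool is a version of Levitin's \textit{Euclidean curve surgery} that moves the endpoint of a typical geodesic at vanishing cost.
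\end{abstract}

\section{Introduction}

The ergodic theorems of von Neumann, Birkhoff and Wiener say that averages over large Euclidean balls converge to the space mean. The \textit{ball averaging problem}, surveyed by Nevo in \cite{Nevo}, asks which other groups and metrics behave this way. Let $G$ be a connected Lie group with a left-invariant Riemannian metric, or a finitely generated group with a word metric, and let $B_r$ be the closed ball of radius $r$ about the identity. Given an ergodic measure-preserving action on a standard probability space $\Omega$, put
\[ \cA_rf(\omega)=\frac{1}{\vol(B_r)}\int_{B_r}f(g^{-1}\omega)\,d\vol(g).\]
The \textit{mean ergodic theorem} holds if $\cA_rf\to\int f$ in $L^2$ for every such action and every $f\in L^2$. The \textit{pointwise ergodic theorem in} $L^p$ holds if $\cA_rf\to\int f$ almost everywhere for every such action and every $f\in L^p$.

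Both theorems hold in groups of polynomial growth, where balls are almost invariant \cite{Breuillard, Calderon, Tessera}, and spectral methods treat the balls of symmetric spaces \cite{Nevo}. Neither approach applies to solvable groups of exponential growth. There is no spectral gap to exploit, and although suitable F{\o}lner sets satisfy both theorems \cite{Lindenstrauss}, the balls do not form a F{\o}lner family. We know of no earlier example of a Riemannian solvable Lie group of exponential growth for which either theorem has been proved.

A companion question concerns the Hardy--Littlewood maximal operator
\[\cM f(y)=\sup_{r>0}\frac{1}{\vol(B_r)}\int_{yB_r}|f|\,d\vol .\]
Gaudry, Giulini, Hulanicki and Mantero asked about its boundedness on solvable Lie groups \cite{GGHM}, and Fujiwara and Nevo pose the problem for homogeneous spaces in general \cite{FN}. It has weak type $(1,1)$ on symmetric spaces of noncompact type \cite{Stromberg} and on harmonic $AN$ groups \cite{ADY}, all of which are nonunimodular solvable groups. In contrast, Fujiwara recently proved that on the unimodular group Sol it is not of weak type $(p,p)$ for any finite $p$ or any left-invariant Riemannian metric. He proved the same for certain word metrics on lamplighter and Baumslag--Solitar groups \cite{Fujiwara}. Our first result shows that higher rank is different.

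\begin{thm}\label{IntroExample}
There is a unimodular Lie group $\R^4\rtimes\R^2$ of exponential growth, with a cocompact lattice and a left-invariant Riemannian metric, for which the mean ergodic theorem holds, the pointwise ergodic theorem holds in $L^p$ for all $p>1$, and $\cM$ is bounded on $L^p$ for all $p>1$.
\end{thm}

This example comes out of a classification. We work with the \textit{Sol-type groups} $G=\prod_{i=1}^nN_i\rtimes A$ studied in \cite{LDPX, Levitin}. Here $A=\R^k$, and $a\in A$ dilates the nilpotent group $N_i$, multiplying its Haar measure by $e^{\alpha_i(a)}$ (see Definition \ref{Def:Sol}). A left-invariant Riemannian metric on $G$ induces an inner product on the quotient $A$, so we may view the \textit{roots} $\alpha_i$ as vectors in $A$. For $S\subset\{1,\dots,n\}$ put
\[\beta_S=\sum_{i\in S}\alpha_i,\qquad h=\max_S|\beta_S|.\]
We call $S$ \textit{extremal} if $|\beta_S|=h$, and then write $v_S=\beta_S/h$. A \textit{chain} is a sequence $\bS=(S_1\supsetneq\dots\supsetneq S_m)$ of $m\ge1$ extremal sets. Its \textit{weight} is
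\[\wt(\bS)=\sum_{j=1}^{m-1}\big(1+\dim\spn\{\alpha_i: i\in S_j\setminus S_{j+1}\}\big).\]
A chain is \textit{dominant} if no chain has greater weight. It is \textit{balanced} if $0$ lies in the affine span of $v_{S_1},\dots,v_{S_m}$.

\begin{thm}[Main Theorem]\label{Main}
Let $G$ be a Sol-type group with any left-invariant Riemannian metric.
\begin{enumerate}
\item The mean ergodic theorem holds if and only if some extremal set properly contains another.
\item If every dominant chain is balanced, then the pointwise ergodic theorem holds in $L^p$ for all $p>1$. Otherwise it fails even for indicator functions.
\end{enumerate}
\end{thm}

Both theorems fail in rank one and for generic metrics, and the mean theorem can hold while the pointwise theorem fails; see Section \ref{sec:Examples}. The same condition governs the maximal operator.

\begin{thm}\label{HL}
Let $G$ be a Sol-type group with any left-invariant Riemannian metric. If $G$ is nonunimodular, or if every dominant chain is balanced, then $\cM$ is bounded on $L^p(G)$ for all $p>1$. In every other case $\cM$ is not of weak type $(p,p)$ for any finite $p$.
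\end{thm}

The negative half of Theorem \ref{HL} contains Fujiwara's theorem on Sol. Finally, the method has a discrete counterpart.

\begin{thm}\label{Discrete}
The finitely presented metabelian group $\F_2[X^{\pm1},(1+X)^{-1}]\rtimes\Z^2$, which has exponential growth, has a word metric for which the mean ergodic theorem holds, the pointwise ergodic theorem holds in $L^p$ for all $p>1$, and $\cM$ is bounded on $\ell^p$ for all $p>1$.
\end{thm}

We do not settle the endpoint $p=1$ in the positive cases, and we do not treat solvable Lie groups that are not of Sol type.

\subsection*{Outline of the paper}

Our starting point is Levitin's description of efficient paths \cite{Levitin}, which extends the rank-one work of Le Donne, Pallier and Xie \cite{LDPX}. Such a path projects to a curve in $A$ that visits one half-space for each root, and it does its moving in $N_i$ during the $i^{\text{th}}$ visit. Levitin's Euclidean curve surgery rests on the observation that a stretch of length $\ell$ can be pushed sideways by $\sqrt{\ell}$ at bounded cost, and that pushes at disjoint locations can be combined. We borrow these ideas, but not the resulting distance formula. Its bounded additive error determines the averages only up to a constant factor, which cannot give convergence.

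Section \ref{sec:Prelim} fixes notation, and Section \ref{sec:Chains} attaches a simplex to each chain. In Section \ref{sec:Balls} we show that most points of $B_r$ are reached by following the directions $v_{S_1},\dots,v_{S_m}$ of a dominant chain in turn. Pushes of size $\sqrt r$ then give a sharp lower bound for the volume. The times spent in the various directions are free parameters, and for a balanced chain they spread the projection of $B_r$ to $A$ over a set comparable to one centered at the origin. In Section \ref{sec:Comparing} we deduce a maximal inequality, and reduce convergence to an almost invariance property.

Section \ref{sec:Surgery} proves that property by surgery: a bounded push on each long stretch of a geodesic moves its endpoint in a measure-preserving way, and adds only $o(1)$ to its length. Theorems \ref{Main} and \ref{HL} are proved in Section \ref{sec:Proofs}, and Theorems \ref{IntroExample} and \ref{Discrete} in Section \ref{sec:Examples}.

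\section{Preliminaries}\label{sec:Prelim}

\subsection*{Sol-type groups}

\begin{Def}\label{Def:Sol}
For $1\le i\le n$, let $N_i$ be a nontrivial simply connected nilpotent Lie group. Let $\varphi_i^s$ be the automorphism of $N_i$ with differential $e^{sD_i}$, where $D_i$ is a derivation whose eigenvalues have positive real part. Let $\alpha_i$ be a nonzero linear form on $A=\R^k$. The associated \textit{Sol-type group} is $G=N\rtimes A$, where $N=\prod_iN_i$ and $a\in A$ acts on $N_i$ by $\varphi_i^{\alpha_i(a)}$. We rescale $D_i$ and $\alpha_i$ so that $D_i$ has trace $1$.
\end{Def}

We write elements as $g=xa=(x,a)$ and put $\sigma=\sum_i\alpha_i$. The measure $dg=dx\,da$ is a right Haar measure, and is also invariant under left translation by $N$. The measure $e^{-\sigma(a)}dg$ is a left Haar measure, so $G$ is unimodular exactly when $\sigma=0$.

Fix a left-invariant Riemannian metric. Let $|g|$ be the distance from the identity $e$ to $g$, and let $V(r)=\int_{B_r}dg$. Since balls are symmetric,
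\begin{equation}\label{eq:averages}
\cA_rf(\omega)=\frac1{V(r)}\int_{B_r}f(g\omega)\,dg,\qquad \cM f(y)=\sup_{r>0}\frac1{V(r)}\int_{B_r}|f(yg^{-1})|\,dg .
\end{equation}
The positive constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $G$ and the metric unless we say otherwise.

\begin{Def}
Choose an inner product on the Lie algebra of $N_i$ with $\langle D_iY,Y\rangle>0$ for all $Y\neq0$. Let $U_i$ be the exponential of its closed unit ball, and scale Haar measure so that $U_i$ has mass $1$. The sets $\varphi_i^sU_i$ increase with $s$. The \textit{height} of $x\in N_i$ is $H_i(x)=\inf\{s:x\in\varphi_i^sU_i\}$. For $M\in\R^n$, the \textit{box} $Q(M)=\prod_i\varphi_i^{M_i}U_i$ has measure $e^{\Sigma M}$, where $\Sigma M=M_1+\dots+M_n$.
\end{Def}

Since $U_iU_i\subset\varphi_i^CU_i$, we have $H_i(xy)\le\max\{H_i(x),H_i(y)\}+C$. Give $N_i$ a left-invariant Riemannian distance $d_i$. Repeatedly halving a path shows that
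\begin{equation}\label{eq:log}
H_i(x)\le C\log(2+d_i(e,x)).
\end{equation}

\subsection*{Paths in coordinates}

For $v\in A$, let $\hat v$ be the vector in the Lie algebra $\mathfrak g$ that projects to $v$ and is orthogonal to $\mathfrak n$. The inner product on $A$ is defined by $|v|=|\hat v|$. If $\gamma(t)=(x(t),a(t))$ is a path, we write its left-invariant velocity as $Y=(w,a')\in\mathfrak n\oplus A$. Then $|a'|\le|Y|$ and $\langle\hat v,Y\rangle=\langle v,a'\rangle$, and $x_i$ has left-invariant velocity $e^{\alpha_i(a)D_i}w_i$. Therefore, at any time when $|Y|\le2$ and $\alpha_i(a(t))\le s$, the rescaled path $\varphi_i^{-s}x_i$ has speed at most
\begin{equation}\label{eq:speed}
Ce^{-c(s-\alpha_i(a(t)))}.
\end{equation}

\begin{lemma}\label{Insertion}
Let $\gamma$ be a path from $e$ to $(x,a)$. Fix $i$ and a time $t$, put $s=\alpha_i(a(t))$, and write $\varphi_i^{-s}x_i=pp'$ with $p=\varphi_i^{-s}x_i(t)$. For any $y\in N_i$, we can change the $N_i$-coordinate of the endpoint to $\varphi_i^s(pyp')$, keeping all other coordinates, at the cost of adding at most $Cd_i(e,y)$ to the length.
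\end{lemma}

\begin{proof}
At time $t$, travel from $\gamma(t)$ to $\gamma(t)y$ inside a coset of $N_i$. Then resume with the same left-invariant velocities as before.
\end{proof}

Since the $N_i$ commute, these insertions can be made for all $i$ at once.

\subsection*{Two classical inequalities}

We use the maximal inequality of Wiener and Calder\'on (\cite{Calderon}; see \cite[\S5]{Nevo}) in the following form. Let $F_s$ be an increasing family of compact symmetric neighborhoods of the identity in a unimodular group, with $\vol(F_sF_s)\le C\vol(F_s)$. Then for any measure-preserving action on a $\sigma$-finite space, the supremum of the averages of $|f|$ over the $F_s$ is bounded on $L^p$ for all $p>1$. This applies to Euclidean balls, to the sets $\varphi_i^sU_i$, and to increasing sequences of finite subgroups of a countable group.

Since the Ricci curvature of $G$ is bounded, the Bishop--Gromov inequality gives
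\begin{equation}\label{eq:BG}
V(r+s)\le e^{Cs}V(r)\qquad(r\ge1,\ s\ge0).
\end{equation}

\section{Linear properties of chains}\label{sec:Chains}

This section describes the endpoint and the root maxima of a polygonal path in $A$ that follows a chain. We begin with the signs of the roots.

\begin{lemma}\label{Signs}
If $S$ is extremal, then $\alpha_i(v_S)>0$ for $i\in S$ and $\alpha_i(v_S)<0$ for $i\notin S$. In particular, $v_S$ determines $S$.
\end{lemma}

\begin{proof}
If $i\in S$, then $|\beta_S-\alpha_i|\le|\beta_S|$, so $2\langle\alpha_i,\beta_S\rangle\ge|\alpha_i|^2>0$. If $i\notin S$, use $|\beta_S+\alpha_i|\le|\beta_S|$ instead.
\end{proof}

Fix a chain $\bS$ and write $v_j=v_{S_j}$. Let $j(i)$ be the largest $j$ with $i\in S_j$, or $0$ if there is none. Define a linear map $\Lambda:A^m\to A\times\R^n$ by
\[\Lambda(q_1,\dots,q_m)=(a,M),\qquad a=q_1+\dots+q_m,\qquad M_i=\alpha_i(q_1+\dots+q_{j(i)}).\]
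Exchanging the order of summation gives
\begin{equation}\label{eq:sum}
\Sigma M=\sum_j\beta_{S_j}(q_j)=h\sum_j\langle v_j,q_j\rangle .
\end{equation}
Let $z_j=\Lambda(0,\dots,v_j,\dots,0)$, with $v_j$ in the $j^{\text{th}}$ place, and let $\cT(\bS)$ be the convex hull of the $z_j$.

\begin{lemma}\label{Simplices}
The $z_j$ are linearly independent, and the simplices $\cT(\bS)$ of distinct chains have disjoint relative interiors.
\end{lemma}

\begin{proof}
It suffices to recover $\bS$ and the $\ell_j$ from a point $(a,M)=\sum\ell_jz_j$ with all $\ell_j>0$. Put $p_j=\ell_1v_1+\dots+\ell_jv_j$, so that $M_i=\alpha_i(p_{j(i)})$. By Lemma \ref{Signs}, $S_1=\{i:M_i>0\}$. For $i\in S_j$ we have $M_i\ge\alpha_i(p_j)$, with equality exactly when $j(i)=j$. Hence
\[\ell_j=\min_{i\in S_j}\frac{M_i-\alpha_i(p_{j-1})}{\alpha_i(v_j)},\]
and $S_{j+1}$ is the set of $i\in S_j$ at which the minimum is not attained. This set is empty exactly when $j=m$.
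\end{proof}

Let $W_0=\spn\{z_j-z_1\}$, and let $W_1$ be the intersection of the image of $\Lambda$ with $\{\Sigma M=0\}$. By \eqref{eq:sum},
\[W_1=W_0+\Lambda(v_1^\perp\times\dots\times v_m^\perp).\]
Write $W(s)$ for the ball of radius $s$ in a subspace $W$, and $\mathbb B$ for the unit ball of $A\times\R^n$. For $r\ge1$ define the symmetric convex body
\[K_r=W_0(r)+W_1(\sqrt r)+\mathbb B .\]

\begin{lemma}\label{BodyVolume}
We have $\vol(K_r)\asymp r^{\kappa(\bS)}$, where $\kappa(\bS)=(k-1+\wt(\bS))/2$.
\end{lemma}

\begin{proof}
Use the partial sums $q_1+\dots+q_j$ as coordinates on $A^m$. The map $\Lambda$ records the last one in full, and for $j<m$ it records the values on the $j^{\text{th}}$ one of the roots indexed by $S_j\setminus S_{j+1}$. So its rank is $k+\wt(\bS)-(m-1)$, and $\dim W_1$ is one less. Since $\dim W_0=m-1$, the exponent is $(\dim W_0+\dim W_1)/2=\kappa(\bS)$.
\end{proof}

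We write $\kappa$ for the common value of $\kappa(\bS)$ on dominant chains. Note that $\wt(\bS)=0$ when $m=1$, and $\wt(\bS)\ge2$ when $m\ge2$.

\section{Geometric properties of balls}\label{sec:Balls}

We now assign a chain to almost every point of $B_r$, and estimate how much of the ball each chain accounts for.

Let $r\ge1$. Almost every $g=(x,a)\in B_r$ is the endpoint of a unique minimizing unit-speed geodesic $\gamma:[0,T]\to G$ from $e$, and we ignore the other points. Let $M_i\ge 0$ be the maximum of $\alpha_i(a(t))$, first attained at time $t_i$, and put $S(t)=\{i:t<t_i\}$. Then
\begin{equation}\label{eq:integral}
\Sigma M=\int_0^T\beta_{S(t)}(a'(t))\,dt\le hr .
\end{equation}

\begin{Def}
The \textit{defect} of $g$ is $\Delta=hr-\Sigma M$. The \textit{chain} of $g$ consists of the extremal values $S_1\supsetneq\dots\supsetneq S_m$ taken by $S(t)$. They are taken on intervals $I_1,\dots,I_m$, whose lengths we denote $\ell_1,\dots,\ell_m$. If no value is extremal, we use a fixed chain with $m=1$ and take $I_1$ empty.
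\end{Def}

\begin{lemma}\label{Shape}
With this notation:
\begin{enumerate}
\item[(a)] $r-\sum_j\ell_j\lesssim\Delta$ and $\sum_j\int_{I_j}|Y-\hat v_j|^2\,dt\lesssim\Delta$.
\item[(b)] $\alpha_i(a(t))\le M_i-c|t-t_i|+C\Delta$ for all $i$ and $t$. The path $\varphi_i^{-M_i}x_i(t)$ has length $\lesssim1+\Delta$, and $H_i(x_i)\le M_i+C\log(2+\Delta)$.
\item[(c)] $(a,M)\in\sum_j\ell_jz_j+C(1+\Delta)\big(W_1(\sqrt r)+\mathbb B\big)$. In particular, $(a,M)\in rz_1+C(1+\Delta)K_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:integral}, $\Delta=h(r-T)+\int_0^T(h-\beta_{S(t)}(a'))\,dt$. The integrand is at least $c$ when $S(t)$ is not extremal. On $I_j$ it equals $h(1-\langle\hat v_j,Y\rangle)=\frac h2|Y-\hat v_j|^2$. This proves (a).

If $t\in I_j$ and $t<t_i$, then $i\in S_j$, so Lemma \ref{Signs} gives
\[\alpha_i(a')\ge\alpha_i(v_j)-|\alpha_i||Y-\hat v_j|\ge c-C|Y-\hat v_j|^2 .\]
If $t\in I_j$ and $t>t_i$, the same bound holds for $-\alpha_i(a')$. The times outside the $I_j$ have total length $\lesssim\Delta$. Integrating from $t$ to $t_i$ gives the first claim of (b). Since also $\alpha_i(a(t))\le M_i$, the other two follow from \eqref{eq:speed} and \eqref{eq:log}.

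For (c), put $q_j=\int_{I_j}a'\,dt$. The interval $I_j$ precedes $t_i$ exactly when $j\le j(i)$, so $(a,M)=\Lambda(q_1,\dots,q_m)+O(\Delta)$. By (a), $\langle v_j,q_j\rangle=\ell_j+O(\Delta)$. By (a) and the Cauchy--Schwarz inequality, the component of $q_j$ in $v_j^\perp$ has norm $\lesssim\sqrt{\Delta r}$. These components contribute a vector in $W_1$.
\end{proof}

The next lemma converts information about $(a,M)$ into an integral estimate. For a Borel function $\psi\ge0$ on $G$, put
\[\psi^*(a)=\sup_{M\in\R^n}e^{-\Sigma M}\int_{Q(M)}\psi(x,a)\,dx .\]

\begin{lemma}\label{Covering}
Let $u\ge0$ be an integer and let $Z\subset A\times\R^n$ be compact. Suppose that every point of a Borel set $\mathcal E\subset B_r$ has $u\le\Delta<u+1$ and $(a,M)\in Z$. Then
\[\int_{\mathcal E}\psi\,dg\le Ce^{hr-u}(2+u)^C\int_{Z+C(1+u)\mathbb B}\psi^*(a)\,da\,dM .\]
If $\psi=1$ and, for some fixed $i$, every point of $\mathcal E$ has $H_i(x_i)<M_i-\sqrt r$, then the right side may be multiplied by $e^{-\sqrt r}$.
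\end{lemma}

\begin{proof}
Let $Z'$ be the set of $(a,M')\in Z+C(1+u)\mathbb B$ with $\Sigma M'\le hr-u+C\log(2+u)$. Let $(x,a)\in\mathcal E$. By Lemma \ref{Shape}(b), there is a unit cube of vectors $M'\ge M$, at distance $O(\log(2+u))$ from $M$, for which $x\in Q(M')$. For these vectors $(a,M')\in Z'$. Thus
\[1_{\mathcal E}(x,a)\le\int_{\R^n}1_{Z'}(a,M')\,1_{Q(M')}(x)\,dM'.\]
Multiply by $\psi$ and integrate, first in $x$. For the last statement, lower the $i^{\text{th}}$ parameter of the box $Q(M')$ by $\sqrt r$.
\end{proof}

We can now determine the volume of balls up to constants. For earlier estimates in rank one, see \cite{GarciaLara, Schwartz}.

\begin{prop}\label{Volume}
For $r\ge1$ we have $V(r)\asymp r^\kappa e^{hr}$. Moreover, for each dominant chain and all large $r$, there is a subset of $B_r$ of measure at least $cV(r)$ on which $a$ lies within $C\sqrt r$ of the convex hull of $rv_1,\dots,rv_m$. If $m=1$, then also $|\langle v_1,a\rangle-r|\le C$ on this subset.
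\end{prop}

\begin{proof}
By Lemmas \ref{Covering}, \ref{Shape}(c) and \ref{BodyVolume}, the points with chain $\bS$ and $u\le\Delta<u+1$ have measure at most
\begin{equation}\label{eq:piece}
Ce^{hr-u}(2+u)^Cr^{\kappa(\bS)}.
\end{equation}
Summing over $u$ and $\bS$ gives the upper bound.

For the lower bound, fix a dominant chain and let $r$ be large. Consider vectors $q_j=\ell_jv_j+s_j$ with
\[\ell_j\ge\frac r{2m},\qquad\sum_j\ell_j=r-C_0,\qquad s_j\perp v_j,\qquad|s_j|\le\sqrt r,\]
where $C_0$ is a constant to be chosen. As in Levitin's surgery lemma, the sideways displacement has bounded cost:
\[|q_j|\le\ell_j+\frac{|s_j|^2}{2\ell_j}\le\ell_j+m .\]
Lift the polygon with sides $q_1,\dots,q_m$ to a path from $e$ orthogonal to the cosets of $N$. It has length at most $r-C_0+m^2$. Its sides have directions close to the $v_j$. So $\alpha_i$ increases at rate at least $c$ until the end of side $j(i)$, and decreases at rate at least $c$ afterward. The endpoint in $A$ and the root maxima are therefore given by $(a,M)=\Lambda(q_1,\dots,q_m)$, and by \eqref{eq:speed} each path $\varphi_i^{-M_i}x_i(t)$ has bounded length.

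By Lemma \ref{Insertion}, we can now reach $(x,a)$ for any $x\in Q(M)$ at bounded extra cost. So for a suitable $C_0$, the ball $B_r$ contains
\[\{(x,\tilde a):|\tilde a-a|\le1,\ M_i-1<H_i(x_i)\le M_i\text{ for all }i\}.\]
By \eqref{eq:sum}, this set has measure $\asymp e^{\Sigma M}\asymp e^{hr}$. As the $\ell_j$ and $s_j$ vary, the points $(a,M)$ cover a translate of $W_0(cr)+W_1(c\sqrt r)$. We can thus choose $\gtrsim r^\kappa$ of them so far apart that the corresponding sets are disjoint. The union of these sets has all the stated properties.
\end{proof}

\section{Comparing ball averages with Euclidean averages}\label{sec:Comparing}

Here we relate averages on $G$ to averages on $A$, first for maximal inequalities and then for convergence. Given a chain, let $E=\spn\{v_1,\dots,v_m\}$. We call the sets $E(s)+E^\perp(s')$ the \textit{cylinders} of the chain.

\begin{prop}\label{Domination}
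Suppose that every dominant chain is balanced. Then for all $r\ge1$ and all Borel $\psi\ge0$,
\[\frac1{V(r)}\int_{B_r}\psi\,dg\le C\sup_P\frac1{\vol(P)}\int_P\psi^*(a)\,da,\]
where $P$ ranges over the cylinders of all chains.
\end{prop}

\begin{proof}
Fix $\bS$ and $u$, and let $\pi:A\times\R^n\to A$ be the projection. By Lemmas \ref{Shape} and \ref{Covering} and Proposition \ref{Volume}, the points with chain $\bS$ and $u\le\Delta<u+1$ contribute at most
\[Ce^{-u}(2+u)^Cr^{\kappa(\bS)-\kappa}\]
times the average of $\psi^*\circ\pi$ over $rz_1+\lambda K_r$, where $\lambda=C(1+u)$.

If $K$ is a symmetric convex body, then its central fiber is its largest, and $\vol(K)\gtrsim\vol(\pi K)\vol(K\cap\ker\pi)$. So the uniform probability measure on $K$ projects to a measure with density at most $C/\vol(\pi K)$. Put $P_r=E(r)+E^\perp(\sqrt r)$. Since $rv_1+\lambda\pi K_r\subset C\lambda P_r$, the average above is at most $C\vol(P_r)/\vol(\pi K_r)$ times the average of $\psi^*$ over the cylinder $C\lambda P_r$. It remains to show that
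\[\frac{\vol(P_r)}{\vol(\pi K_r)}\lesssim r^{\kappa-\kappa(\bS)},\]
after which we may sum over $u$ and $\bS$.

The space $\pi W_0=\spn\{v_j-v_1\}$ equals $E$ if $\bS$ is balanced, and has codimension $1$ in $E$ otherwise. The space $\pi W_1$ equals $A$ if $m\ge2$, because $v_1^\perp\neq v_2^\perp$: indeed $v_1\ne v_2$, and $v_1\ne-v_2$ since any root indexed by $S_2$ is positive on both. If $m=1$, then $\pi W_1=v_1^\perp$. There are three cases.
\begin{itemize}
\item If $\bS$ is balanced, then $m\ge2$ and the ratio is bounded.
\item If $\bS$ is unbalanced and $m\ge2$, the ratio is $\asymp r^{1/2}$. Since $\bS$ is not dominant, $\kappa-\kappa(\bS)\ge\frac12$.
\item If $m=1$, the ratio is $\asymp r$. Dominant chains are balanced and so have weight at least $2$, which gives $\kappa-\kappa(\bS)\ge1$.\qedhere
\end{itemize}
\end{proof}

\begin{cor}\label{Maximal}
Suppose that every dominant chain is balanced, and let $G$ act on a $\sigma$-finite measure space preserving the measure. Then for all $p>1$ the operators
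\[f\mapsto\sup_{r\ge1}\frac1{V(r)}\int_{B_r}|f(xa\omega)|\,dx\,da\quad\text{and}\quad f\mapsto\sup_{r\ge1}\frac1{V(r)}\int_{B_r}|f(a\omega)|\,dx\,da\]
are bounded on $L^p$.
\end{cor}

\begin{proof}
For $\psi(x,a)=|f(xa\omega)|$ we have $\psi^*(a)\le(\cM_1\cdots\cM_nf)(a\omega)$, where $\cM_i$ is the maximal operator of the sets $\varphi_i^sU_i$. For $\psi(x,a)=|f(a\omega)|$ we have $\psi^*(a)=|f(a\omega)|$. The supremum over the cylinders of one chain is at most the composition of the maximal operators of balls in $E$ and in $E^\perp$. All of these operators are bounded by the Wiener--Calder\'on inequality.
\end{proof}

Balls are not almost invariant under $G$, but a much weaker property suffices for convergence. We state it in a form that also covers discrete groups. The proof applies Riesz's decomposition into invariant functions and coboundaries twice.

\begin{Def}\label{Def:Invariance}
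Let $G=N\rtimes A$ be locally compact and second countable, with $A=\R^k$ or $\Z^k$, and let $N_0$ be a closed normal subgroup of $N$. Let $\mu_r$ be absolutely continuous measures on $G$ of mass at most $1$, and let $\bar\mu_r$ be their images on $(N/N_0)\times A$ under $xa\mapsto(xN_0,a)$. The family is \textit{almost invariant relative to} $N_0$ if, as $r\to\infty$:
\begin{enumerate}
\item[(I1)] left translation by any fixed $y\in N_0$ changes $\mu_r$ by $o(1)$ in total variation;
\item[(I2)] translation of the $A$-coordinate by any fixed $b\in A$ changes $\bar\mu_r$ by $o(1)$ in total variation;
\item[(I3)] for each $\eta>0$ there is a compact $\mathcal K\subset N/N_0$ with $\limsup\bar\mu_r(\mathcal K^c\times A)\le\eta$.
\end{enumerate}
\end{Def}

We write $\mu_rf(\omega)=\int f(g\omega)\,d\mu_r(g)$. Our families will be indexed by integers or depend continuously on $r$, so suprema over $r$ are measurable.

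\begin{prop}\label{Criterion}
Let $\mu_r$ be almost invariant relative to $N_0$. Let $G$ act on a probability space $\Omega$ preserving the measure, and suppose that every $N_0$-invariant function of mean zero in $L^2$ is orthogonal to the $A$-invariant functions. Then $\mu_rf\to0$ in $L^2$ for every $f\in L^2$ of mean zero. The convergence holds almost everywhere if, in addition, the operators $\sup_r\int|f(xa\omega)|\,d\mu_r$ and $\sup_r\int|f(a\omega)|\,d\mu_r$ are bounded on $L^2$.
\end{prop}

\begin{proof}
For a family of functions $F_r$, let $\|F_r\|_*$ mean $\limsup\|F_r\|_2$ when proving the first statement, and $\|\limsup|F_r|\|_2$ when proving the second. In both cases $\|\mu_rf\|_*\le C\|f\|_2$. So it suffices to show that $\|\mu_rf\|_*=0$ on a set with dense span in the functions of mean zero.

If $f=F-F\circ y$ with $F$ bounded and $y\in N_0$, then $\mu_rf\to0$ uniformly by (I1). The orthogonal complement of these functions consists of the $N_0$-invariant functions. We may therefore take $f$ to be $N_0$-invariant, bounded and of mean zero. After convolving with a function in $C_c(N)$, we may also assume that $x\mapsto f\circ x$ is continuous from $N$ to $L^\infty$. This map factors through $N/N_0$, and its values are $N_0$-invariant and of mean zero.

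Given $\eta>0$, choose $\mathcal K$ as in (I3). Partition it into finitely many Borel sets $\mathcal K_l$, on each of which $f\circ x$ is within $\eta$ in $L^\infty$ of one of its values $F_l$. Put
\[T_{r,l}F(\omega)=\int_{\mathcal K_l\times A}F(a\omega)\,d\bar\mu_r .\]
Then
\[\|\mu_rf\|_*\le\sum_l\|T_{r,l}F_l\|_*+\eta(1+\|f\|_\infty).\]
We have $\|T_{r,l}F\|_*\le C\|F\|_2$ for all $F$. By (I2), $T_{r,l}(F-F\circ b)\to0$ uniformly whenever $F$ is bounded and $b\in A$. By hypothesis, $F_l$ lies in the closed span of such differences. So $\|T_{r,l}F_l\|_*=0$, and we let $\eta\to0$.
\end{proof}

\section{Surgery on geodesics}\label{sec:Surgery}

Throughout this section we assume that some extremal set properly contains another, so that every dominant chain has $m\ge2$. Our goal is to cut the uniform measure on $B_r$ into finitely many almost invariant families. Surgery needs room, so we first discard the points whose geodesics do not provide it.

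\begin{Def}
Let $0<\epsilon<1$. A point of $B_r$ is $\epsilon$-\textit{typical} if its chain is dominant, $\Delta\le1/\epsilon$, $\ell_j\ge\epsilon r$ for all $j$, and $H_i(x_i)\ge M_i-\sqrt r$ for all $i$.
\end{Def}

\begin{lemma}\label{MostAreTypical}
There is a function $\eta(\epsilon)$, tending to $0$ with $\epsilon$, such that the points of $B_r$ that are not $\epsilon$-typical have measure at most $(\eta(\epsilon)+o(1))V(r)$ as $r\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:piece}, chains that are not dominant account for a proportion $O(r^{-1/2})$ of the ball, and defects greater than $1/\epsilon$ for a proportion $O(e^{-1/(2\epsilon)})$. By the last statement of Lemma \ref{Covering}, the condition on heights fails on a proportion $O(e^{-\sqrt r})$.

Suppose that the chain is dominant, $u\le\Delta<u+1$, and $\ell_j<\epsilon r$. Let $\cT'$ be the part of $\cT(\bS)$ where the $j^{\text{th}}$ barycentric coordinate is at most $\epsilon$. Since $m\ge2$, parts (a) and (c) of Lemma \ref{Shape} place $(a,M)$ in
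\[r\cT'+C(1+u)\big(W_1(\sqrt r)+\mathbb B\big).\]
This set has volume $\lesssim(1+u)^{k+n}(\epsilon+r^{-1/2})r^\kappa$. By Lemma \ref{Covering}, such points form a proportion $O(\epsilon+r^{-1/2})$.
\end{proof}

In the rest of the section, constants may depend on $\epsilon$ and on the fixed group elements involved. Let $g$ be $\epsilon$-typical. If $i\in S_1$, then $t_i\ge\epsilon r$. If $i\notin S_1$, then $t_i\lesssim\Delta$ by Lemma \ref{Shape}(a). So for large $r$, Lemma \ref{Shape}(b) gives
\begin{equation}\label{eq:dichotomy}
M_i\ge cr\ \text{ and }\ H_i(x_i)\ge cr\quad(i\in S_1),\qquad\qquad H_i(x_i)\le C\quad(i\notin S_1).
\end{equation}

We now perform one surgery on each long stretch of the geodesic. Write $N_S=\prod_{i\in S}N_i$.

\begin{lemma}\label{Surgery}
Fix $\epsilon$, a dominant chain $\bS$, and vectors $b_1,\dots,b_m\in A$ with $\sum_j\langle v_j,b_j\rangle=0$. Put $(b,\lambda)=\Lambda(b_1,\dots,b_m)$ and
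\[\Phi(x,a)=\big((\varphi_i^{\lambda_i}x_i)_i,\ a+b\big).\]
Then $\Phi$ preserves $dg$. Moreover $|\Phi(g)|\le|g|+o(1)$ as $r\to\infty$, uniformly over $\epsilon$-typical $g\in B_r$ with chain $\bS$. For fixed $y\in N_{S_1}$, we likewise have $|yg|\le|g|+o(1)$.
\end{lemma}

\begin{proof}
The Jacobian of $\Phi$ is $e^{\Sigma\lambda}$, which is $1$ by \eqref{eq:sum}.

Let $\gamma$ be the geodesic to $g$, with velocity $Y=(w,a')$, and let $J_j$ be the middle third of $I_j$. Define $\theta:[0,T]\to A$ by $\theta(0)=0$, with $\theta'=b_j/|J_j|$ on $J_j$ and $\theta'=0$ elsewhere. Let $\tilde\gamma$ be the path from $e$ with left-invariant velocity $(w,a'+\theta')$. Its $A$-coordinate ends at $a+b$.

Write $\Theta=(0,\theta')\in\mathfrak g$. Since $|Y|=1$, we have $|Y+\Theta|\le1+\langle Y,\Theta\rangle+\frac12|\Theta|^2$. So the length of $\tilde\gamma$ exceeds $T$ by at most
\[\sum_j\langle v_j,b_j\rangle+\sum_j\int_{J_j}\Big(\langle Y-\hat v_j,\Theta\rangle+\tfrac12|\Theta|^2\Big)dt .\]
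The first sum vanishes. The second is $O(r^{-1/2})$, by Lemma \ref{Shape}(a), the Cauchy--Schwarz inequality, and the bound $\int|\Theta|^2\lesssim1/r$.

It remains to correct the coordinates $\tilde x_i$ of the endpoint. Let $I$ be the component of $[0,T]\setminus\bigcup_jJ_j$ that contains $t_i$. On $I$ we have $\theta=b_1+\dots+b_{j(i)}$, and so $\alpha_i(\theta)=\lambda_i$. Hence the two rescaled paths
\[\varphi_i^{-M_i}x_i(t)\qquad\text{and}\qquad\varphi_i^{-M_i-\lambda_i}\tilde x_i(t)\]
have the same left-invariant velocity on $I$, where their length is bounded by Lemma \ref{Shape}(b). Outside $I$ we have $|t-t_i|\ge\epsilon r/3$, so both have length $O(e^{-cr})$ there, by Lemma \ref{Shape}(b) and \eqref{eq:speed}. Cutting at $t_i$ and at the ends of $I$, we may write their endpoints as
\[p_1p_2p_3p_4\qquad\text{and}\qquad\tilde p_1p_2p_3\tilde p_4,\]
where $p_2,p_3$ are bounded and the other four factors tend to $e$. Apply Lemma \ref{Insertion} to $\tilde\gamma$ at time $t_i$, inserting
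\[(p_2^{-1}\tilde p_1^{-1}p_1p_2)(p_3p_4\tilde p_4^{-1}p_3^{-1}).\]
This element tends to $e$, so the cost is $o(1)$. The rescaled endpoint becomes $p_1p_2p_3p_4$, which means that the $N_i$-coordinate becomes $\varphi_i^{\lambda_i}x_i$. Doing this for all $i$ produces a path to $\Phi(g)$.

To reach $yg$, apply Lemma \ref{Insertion} to $\gamma$ at time $t_i$ for each $i\in S_1$, inserting $p^{-1}(\varphi_i^{-M_i}y_i)p$ with $p=\varphi_i^{-M_i}x_i(t_i)$. Here $p$ is bounded and $M_i\ge cr$, so the cost is again $o(1)$.
\end{proof}

For $S\subset\{1,\dots,n\}$, let $B_r^S$ be the set of $g\in B_r$ such that $H_i(x_i)>\sqrt r$ holds exactly for $i\in S$. These sets partition $B_r$. Let $\mu_r^S$ be the restriction of $dg/V(r)$ to $B_r^S$.

\begin{prop}\label{Invariance}
For each $S$, the family $\mu_r^S$ is almost invariant relative to $N_S$.
\end{prop}

\begin{proof}
Fix $\epsilon$, let $r$ be large, and let $\cP$ be the set of $\epsilon$-typical points of $B_r^S$. By \eqref{eq:dichotomy}, the chain of each point of $\cP$ has $S_1=S$, and the coordinates $x_i$ with $i\notin S$ are bounded on $\cP$. With Lemma \ref{MostAreTypical}, this gives (I3).

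To prove (I2), fix $b\in A$. For each dominant chain with $S_1=S$, choose $b_1,\dots,b_m$ with $\sum b_j=b$ and $\sum\langle v_j,b_j\rangle=0$. This is possible because $v_1\ne v_2$. Define $\Psi:\cP\to G$ by applying to each point the map $\Phi$ that belongs to its chain.

We claim that $\Psi$ is injective. For $g\in\cP$, the vector
\[\frac1r\big(a,(\max\{H_i(x_i),0\})_i\big)\]
is within $o(1)$ of $(a,M)/r$. By Lemma \ref{Shape}(c), it is therefore within $o(1)$ of the compact part of $\cT(\bS)$ where all barycentric coordinates are at least $\epsilon$. The same is true with $\Psi(g)$ in place of $g$. These compact sets are pairwise disjoint by Lemma \ref{Simplices}. So $\Psi(g)$ determines the chain of $g$, and hence $g$.

Thus $\Psi$ is a measure-preserving injection. By Lemma \ref{Surgery} its image lies in $B_{r+o(1)}$, and by \eqref{eq:dichotomy} it does not change which heights exceed $\sqrt r$. By \eqref{eq:BG}, all but $o(V(r))$ of $\Psi(\cP)$ therefore lies in $B_r^S$. So both $\cP$ and $\Psi(\cP)$ differ from $B_r^S$ by sets of measure at most $(\eta(\epsilon)+o(1))V(r)$. Since $\lambda_i=0$ for $i\notin S$, the map $\Psi$ induces translation by $b$ on $(N/N_S)\times A$. This translation therefore changes $\bar\mu_r^S$ by at most $2\eta(\epsilon)+o(1)$. Letting $\epsilon\to0$ proves (I2).

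The same argument, with $\Psi$ replaced by left translation by $y\in N_S$, proves (I1).
\end{proof}

\section{Convergence and divergence of ball averages}\label{sec:Proofs}

We can now prove the two classification theorems. The counterexamples all come from averages that concentrate in a short interval far from the origin. This is the mechanism behind the divergence of moving averages \cite{BJR}, and behind the examples of \cite{Fujiwara}.

\begin{lemma}\label{Drift}
If some dominant chain is unbalanced, there is a linear form $\xi$ on $A$ such that, for all large $r$, a proportion at least $c$ of $B_r$ satisfies $|\xi(a)-r|\le C\sqrt r$.
\end{lemma}

\begin{proof}
Since $0$ is not in the affine span of the $v_j$, there is a $\xi$ with $\xi(v_j)=1$ for all $j$. Apply Proposition \ref{Volume}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Consider an ergodic action. Each element of $N_i$ has $A$-conjugates tending to $e$, so every $A$-invariant function in $L^2$ is $G$-invariant (Mautner's argument), and thus constant. The orthogonality hypothesis of Proposition \ref{Criterion} therefore holds for every $N_0$.

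Suppose that some extremal set properly contains another. We have $\cA_rf=\sum_S\mu_r^Sf$, so Propositions \ref{Invariance} and \ref{Criterion}, applied to $f-\int f$, give the mean ergodic theorem. If every dominant chain is balanced, then dominant chains have $m\ge2$, so the same propositions apply. Corollary \ref{Maximal} then supplies the maximal hypotheses, and we obtain convergence almost everywhere for $f\in L^2$. The maximal inequality in $L^p$ extends this from bounded functions to all of $L^p$, for every $p>1$.

Suppose next that no extremal set contains another. Then every chain has $m=1$ and is dominant. Fix an extremal $S$, and let $\rho_r$ be the distribution of $\langle v_S,a\rangle$ under $dg/V(r)$ on $B_r$. By Proposition \ref{Volume}, $\rho_r([r-C,r+C])\ge c$ for large $r$. So $\|\rho_r*1_{[-2C,2C]}\|_2$ does not tend to $0$. By Plancherel's theorem and dominated convergence, there is a $\tau\ne0$ at which the Fourier transform of $\rho_r$ does not tend to $0$. Let $G$ act on the circle by rotation through the angle $\tau\langle v_S,a\rangle$. This action is transitive, and the mean ergodic theorem fails for $f(\omega)=e^{i\omega}$.

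Finally, suppose that some dominant chain is unbalanced, and take $\xi,c,C$ from Lemma \ref{Drift}. Choose large numbers $L_1,L_2,\dots$ with rationally independent reciprocals and with $\sum_l2C\sqrt{2L_l}/L_l<c$. Let $G$ act on $\Omega=\prod_l\R/L_l\Z$ by adding $\xi(a)$ to every coordinate. This action is ergodic. The set
\[\mathcal E=\big\{\omega:\ \omega_l\in[-C\sqrt{2L_l},C\sqrt{2L_l}]\text{ for some }l\big\}\]
has measure less than $c$. For each $\omega$ and $l$, there is an $r\in[L_l,2L_l]$ with $\omega_l+r=0$ in $\R/L_l\Z$. For this $r$ we have $\cA_r1_{\mathcal E}(\omega)\ge c$. So $\limsup\cA_r1_{\mathcal E}\ge c>\int1_{\mathcal E}$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{HL}]
The part of $\cM$ with $r\le1$ is bounded on $L^p$ by the Vitali covering argument, so we consider $r\ge1$.

Suppose that $G$ is unimodular. If every dominant chain is balanced, apply Corollary \ref{Maximal} to the action $g\cdot y=yg^{-1}$ of $G$ on itself. Otherwise take $\xi,c,C$ from Lemma \ref{Drift}, and regard $\xi$ as a homomorphism $G\to\R$. Let $L$ be large. By amenability there is a compact set $F$ of positive measure with $\vol(FB_{2L})\le2\vol(F)$. By averaging over $\tau$, we can choose $\tau\in[0,L]$ so that
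\[\mathcal E=\big\{y\in FB_{2L}:\ \xi(y)\text{ is within }C\sqrt{2L}\text{ of }\tau+L\Z\big\}\]
has measure $\lesssim L^{-1/2}\vol(F)$. For $y\in F$, choose $r\in[L,2L]$ with $\xi(y)-r\in\tau+L\Z$. Then \eqref{eq:averages} gives $\cM1_{\mathcal E}(y)\ge c$. Letting $L\to\infty$ rules out weak type $(p,p)$.

Suppose now that $\sigma\ne0$. Let $1<p<\infty$ and put $\vartheta=1/p$. The operator $f\mapsto f(\,\cdot\,g^{-1})$ has norm $e^{-\vartheta\sigma(a)}$ on $L^p(G,\vol)$. For each $S$, the vector
\[\beta_S-\vartheta\sigma=(1-\vartheta)\beta_S+\vartheta(-\beta_{S^c})\]
is a proper convex combination of two distinct vectors of norm at most $h$. Hence $h'=\max_S|\beta_S-\vartheta\sigma|$ is less than $h$. As in \eqref{eq:integral}, every point of $B_r$ satisfies $\Sigma M-\vartheta\sigma(a)\le h'r$. We also have $|a|,|M|,\Delta\lesssim r$. Covering by boxes as in the proof of Lemma \ref{Covering} gives
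\[\int_{B_r}e^{-\vartheta\sigma(a)}\,dg\le Cr^Ce^{h'r}.\]
So the average over balls of radius $r$ has norm at most $Cr^Ce^{-(h-h')r}$ on $L^p$. These norms are summable over integers $r$, and \eqref{eq:BG} reduces the supremum to integer radii.
\end{proof}

\section{Examples}\label{sec:Examples}

If $S\supsetneq S'$ are extremal, then $\beta_S\ne\pm\beta_{S'}$ by Lemma \ref{Signs}. This is impossible in rank one. In general, it makes $|\beta_S|=|\beta_{S'}|$ a nontrivial linear condition on the dual inner product. So both ergodic theorems fail for generic metrics.

On the other hand, consider $\R^3\rtimes\R^2$ with three unit roots at mutual angles $2\pi/3$. Every nonempty proper subset is extremal, and the dominant chains have $m=2$ and are unbalanced. Here the mean ergodic theorem holds and the pointwise theorem fails. One more root is enough to balance the chains.

\subsection*{A six-dimensional Lie group}

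\begin{proof}[Proof of Theorem \ref{IntroExample}]
Fix $0<\phi<\pi/6$, and let $u_1,u_2,u_3$ be the unit vectors in $\R^2$ at angles $-\phi,0,\phi$. Take $N_i=\R$ for $1\le i\le4$, with roots
\[\alpha_1=u_1,\qquad\alpha_2=u_2-u_1,\qquad\alpha_3=u_3-u_2,\qquad\alpha_4=-u_3,\]
and any left-invariant metric that induces the standard inner product on $\R^2$. Then $\sigma=0$, so $\beta_{S^c}=-\beta_S$ and it suffices to list the $\beta_S$ with $4\notin S$. Those with $1\in S$ are $u_1,u_2,u_3$ and $u_1-u_2+u_3=(2\cos\phi-1)u_2$. Those with $1\notin S$ have norm at most $2\sin\phi<1$.

So $h=1$, and the extremal sets are $\{1\},\{1,2\},\{1,2,3\}$ and their complements. The dominant chains are
\[\{1,2,3\}\supset\{1,2\}\supset\{1\}\qquad\text{and}\qquad\{2,3,4\}\supset\{3,4\}\supset\{4\}.\]
The directions of each are three distinct points of a circle, which affinely span the plane. Both chains are thus balanced, and Theorems \ref{Main} and \ref{HL} apply.

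To obtain a lattice, we perturb. The map $(\alpha_i)_i$ embeds $A$ as a plane in the hyperplane $\{\Sigma M=0\}$ of $\R^4$. By Dirichlet's unit theorem, the logarithms of the totally positive units of a totally real quartic field form a lattice in this hyperplane. Change the linear forms $\alpha_i$ slightly, keeping $\sigma=0$, so that the plane is spanned by lattice vectors. The corresponding units form a group $\Z^2$ that preserves the ring of integers $\mathcal O\subset\R^4$, and $\mathcal O\rtimes\Z^2$ is a cocompact lattice in $G$.

The forms $\beta_{\{1\}},\beta_{\{1,2\}},\beta_{\{1,2,3\}}$ are pairwise nonproportional. So there is a unique inner product giving each of them norm $1$, and it is close to the standard one. The strict inequalities for the other $\beta_S$ persist, and the extremal sets do not change.
\end{proof}

\subsection*{A finitely presented group}

Let $R=\F_2[X^{\pm1},(1+X)^{-1}]$. For $x\in R$, let $H_1(x),H_2(x),H_3(x)$ be the orders of the poles of $x$ at $0,1,\infty$, with zeros counted negatively. Let $A=\{a\in\Z^3:\Sigma a=0\}$ act on $R$ through multiplication by $[a]=X^{-a_1}(1+X)^{-a_2}$, so that $H_i([a])=a_i$. The group $\Gamma=R\rtimes A$ is the torsion version of Baumslag's group \cite{Baumslag}, and is finitely presented \cite{BNW}.

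We call the six vectors $e_i-e_j\in A$ \textit{steps}. Our generators are the products $yay'$, where $a$ is a step and $y,y'\in\F_2\subset R$. The fractional linear maps permuting $0,1,\infty$ give automorphisms of $\Gamma$ that preserve this generating set and permute the three indices.

For $M\in\Z_{\ge0}^3$, put $Q(M)=\{x:H_i(x)\le M_i\text{ for all }i\}$. By partial fractions, this space has dimension $\Sigma M+1$, and
\begin{equation}\label{eq:partial}
Q(M)=Q(M_1,0,0)+Q(0,M_2,0)+Q(0,0,M_3).
\end{equation}
For $g=(x,a)$ put $H_i=\max\{0,a_i,H_i(x)\}$ and $H=(H_1,H_2,H_3)$. The word metric is given exactly by half-space visiting paths. Stein and Taback computed a closely related metric in \cite{SteinTaback}.

\begin{lemma}\label{WordMetric}
Let $r\ge2$ be an integer. Then $(x,a)\in B_r$ if and only if some path of at most $r$ steps from $0$ to $a$ has coordinatewise maximum $M\ge H$.
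\end{lemma}

\begin{proof}
The words that project to a given path $a(0),\dots,a(T)$ with $T\ge1$ represent exactly the elements $(x,a(T))$ with $x$ in the span of the $[a(t)]$. This span lies in $Q(M)$. Each step increases $\Sigma M$ by at most $1$, and when it does, the new monomial lies outside the previous space $Q(M)$. By induction, the span equals $Q(M)$. When $T=0$, the space $Q(0)=\F_2$ is reached in two steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Discrete}]
Let $(x,a)\in B_r$ and put $\Delta=r-\Sigma H$. Take a path of $T\le r$ steps as in Lemma \ref{WordMetric}, and let $t_i$ be the first time its $i^{\text{th}}$ coordinate equals $M_i$. Up to symmetry, $t_1\le t_2\le t_3$.

As in \eqref{eq:integral}, $\Sigma M$ is a sum over the steps, to which the $t^{\text{th}}$ step contributes the sum of its coordinates indexed by $\{i:t\le t_i\}$. A step contributes at most $1$. It contributes $1$ only if it lies between $t_1$ and $t_3$ and is one of
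\[f_1=e_2-e_1,\qquad f_2=e_3-e_1,\qquad f_3=e_3-e_2 .\]
At least $r-\Delta$ steps do so. Since $t_1\ge H_1$ and $T-t_3\ge H_3-a_3$, we obtain
\begin{equation}\label{eq:ends}
H_1+(H_3-a_3)\le\Delta .
\end{equation}
Also, $a$ lies within $O(\Delta)$ of the triangle with vertices $rf_1,rf_2,rf_3$. By \eqref{eq:ends}, for given $a$ and $\Delta$ there are at most $6(\Delta+1)^2$ possibilities for $H$. For each of them $x$ lies in $Q(H)$, which has $2^{r-\Delta+1}$ elements.

Conversely, fix $L\ge0$ and let $r$ be large. Let $\cP_L$ be the set of $(x,a)\in\Gamma$ that satisfy \eqref{eq:ends} and $\Delta\le L$, and for which $a=\sum n_jf_j$ with $\sum n_j=r$ and all $n_j\ge\sqrt r$. Write $u=H_1$ and $u'=H_3-a_3$, so that $H_2=n_1-\Delta-u-u'$. Follow the steps
\[e_1-e_2,\qquad f_1,\qquad f_2,\qquad f_3,\qquad e_2-e_3\]
in this order, repeated respectively
\[u,\qquad H_2+u,\qquad-a_1-H_2,\qquad H_2-a_2+u',\qquad u'\]
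times. These numbers are nonnegative. The path ends at $a$, has maximum at least $H$, and has length $\Sigma H+u+u'\le r$. So $\cP_L\subset B_r$.

Let $R_0=\{x:H_1(x)\le0\}$. The class of $x$ modulo $R_0$ is its polar part at $0$, and determines $u$. On $\cP_L$ we have $H_2>\max\{0,a_2\}$ and $a_3>0$. So for a given class and given $a,u',\Delta$, partial fractions show that the number of $x$ is $2^{r-\Delta-u}$ if $u'=0$, and half that if $u'>0$. This number does not depend on $a$. In particular $|\cP_0|\asymp r^22^r$, and together with the upper bound above this gives $|B_r|\asymp r^22^r$.

Put $\cM_Rf(\omega)=\sup_M|Q(M)|^{-1}\sum_{x\in Q(M)}|f(x\omega)|$. By \eqref{eq:partial}, this is at most a composition of three Wiener--Calder\'on maximal operators. Our count of the possible $H$ gives
\[\frac1{|B_r|}\sum_{(x,a)\in B_r}|f(xa\omega)|\le\frac C{r^2}\sum_{|a|\le Cr}(\cM_Rf)(a\omega).\]
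The same bound holds with $|f(a\omega)|$ on the left and $|f|$ in place of $\cM_Rf$ on the right. So the conclusions of Corollary \ref{Maximal} hold for $\Gamma$. In particular $\cM$ is bounded on $\ell^p(\Gamma)$ for $p>1$.

Let $\mu_r$ be counting measure on $\cP_L$, divided by $|B_r|$. This family is almost invariant relative to $R_0$. Indeed, adding a fixed element of $R_0$ to $x$ does not change $H$ on $\cP_L$ once $r$ is large, which gives (I1). The measure $\bar\mu_r$ is the product of a measure on a fixed finite subset of $R/R_0$ with counting measure on a triangle of side $\asymp r$, which gives (I2) and (I3).

To check the orthogonality hypothesis of Proposition \ref{Criterion}, consider an ergodic action and an $R_0$-invariant $F\in L^2$ of mean zero. The function $F\circ a$ is invariant under $\{x:H_1(x)\le-a_1\}$. For any $s$, the projection of $F$ to the $A$-invariant functions is the limit of the averages of $F\circ a$ over large squares in $\{a_1\le-s\}$. This projection is therefore invariant under all of $R$, and so it is zero. Thus $\mu_rf\to0$ almost everywhere for every $f\in L^2$ of mean zero.

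The same holds for the six images of $\cP_L$ under permutations of the indices. These images are disjoint for large $r$: on $\cP_L$, the only index with $H_i\le L$ is $1$, and the only index with $H_i-a_i\le L$ is $3$. A point of $B_r$ outside their union either has $\Delta>L$, or has $a$ within $O(\sqrt r)$ of the boundary of one of the six triangles. Such points form a proportion at most $C\sum_{\Delta>L}(\Delta+1)^22^{-\Delta}+o(1)$ of $B_r$. Letting $L\to\infty$ shows that $\cA_rf\to\int f$ almost everywhere for bounded $f$. The mean ergodic theorem follows by density, and the pointwise theorem in $L^p$ follows from the maximal inequality.
\end{proof}

\end{document}
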